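\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Kobayashi--Ochiai type inequality]
{A Kobayashi--Ochiai type inequality for Gorenstein Fano varieties of arbitrary Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put $t_0=1$ and $t_{j+1}=t_j(t_j+1)$. Let $X$ be a Gorenstein canonical weak Fano $n$-fold with $-K_X\sim_{\mathbb Q}qA$, where the Weil divisor $A$ is Cartier outside a closed subset of dimension $s\leq n-2$. We prove that
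\[
q\leq t_{s+1}\,(t_{s+1}+n-s-1).
\]
For every $s$, equality occurs in infinitely many dimensions. The extreme cases are the Kobayashi--Ochiai bound $n+1$ and the optimal bound $6,42,1806,\dots$ for the $\mathbb Q$-Fano index. As an application of the method, we prove Nill's conjectural bound $(-K_X)^n\leq 2t_{n-1}^2$ when $q\geq 2t_{n-1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Fano} (resp.\ \emph{weak Fano}) variety is a normal projective variety $X$ with $-K_X$ ample (resp.\ nef and big). One of its first invariants is the \emph{$\mathbb Q$-Fano index} $q_{\mathbb Q}(X)$, which measures how divisible $-K_X$ is among Weil divisors (see \S\,\ref{sub.index}). Kobayashi and Ochiai \cite{ko} showed that it is at most $n+1$ for a Fano manifold of dimension $n$.

Singularities allow much larger values. In dimension three, the optimal bound is $66$ for canonical singularities by Jiang and Liu \cite{jl}. It is $42$ for Gorenstein canonical singularities by Liu \cite{liu25}, whose proof combines a Kawamata--Miyaoka type inequality with the Riemann--Roch formula and Prokhorov's degree bound \cite{prokhorov}. In higher dimensions, there are results for weighted projective spaces \cite{nill,liuwps}, and the largest indices are the subject of conjectures of Wang \cite{wang}. They involve the numbers
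\[
t_0=1,\qquad t_{j+1}=t_j(t_j+1),
\]
that is, $1,2,6,42,1806,\dots$. The numbers $t_j+1$ form Sylvester's sequence.

Our main result bounds the index of a Gorenstein canonical weak Fano variety in every dimension, and shows how the bound depends on the size of the singular locus. We assume neither Picard number one nor $\mathbb Q$-factoriality. The empty set has dimension $-1$.

\begin{thm}\label{thm.main}
Let $X$ be a Gorenstein canonical weak Fano variety of dimension $n\geq 2$. Let $-K_X\sim_{\mathbb Q}qA$ for a positive integer $q$ and a Weil divisor $A$. Suppose that $A$ is Cartier outside a closed subset of dimension at most $s$, where $-1\leq s\leq n-2$. Then
\[
q\leq t_{s+1}\,(t_{s+1}+n-s-1).
\]
The bound is attained whenever $n-s-1$ is prime to $t_{s+1}$.
\end{thm}

Thus the index grows linearly with $\dim X$, and doubly exponentially only with the dimension of the singular locus. Since $s=n-2$ is always allowed, we obtain the following.

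\begin{cor}\label{cor.main}
Let $X$ be a Gorenstein canonical weak Fano variety of dimension $n\geq2$. Then $q_{\mathbb Q}(X)\leq t_n$, and this is optimal for every $n$. If the singular locus of $X$ has dimension $0$, $1$ or $2$, then $q_{\mathbb Q}(X)$ is at most $2(n+1)$, $6(n+4)$ or $42(n+39)$, respectively.
\end{cor}

The proof, given in \S\,\ref{sec.slope} and \S\,\ref{sec.index}, studies the Harder--Narasimhan filtration of the canonical extension of $\mathcal T_X$. The slopes bound the degrees of the leaves of the destabilizing foliations. Conversely, integrality on a leaf bounds the slopes along curves in that leaf. In higher Picard number these two estimates concern different curve classes. We reconcile them by choosing the movable class whose Harder--Narasimhan polygon exceeds a given polygon the least. If it still exceeds it, then curves in the smallest relevant leaf give a better class.

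Several ingredients come from earlier work. The canonical extension was used for arbitrary Picard number by Liu \cite{liu26}, whose rank one argument is a precursor of Proposition \ref{prop.leaf}. Proposition \ref{prop.degree} is a leafwise form of the jet estimates of Lyu and Zhang \cite{lz} and of Bie and Yu \cite{by}, in the spirit of the algebraicity criteria of \cite{bm,cp}. Bie and Yu also use integrality on leaves, for $4$-folds of Picard number one. The comparison of products with sums is modelled on Soundararajan's treatment of Egyptian fractions \cite{sound}.

\subsection{Application to degrees of Gorenstein canonical Fano varieties}

Nill \cite{nill} conjectured that a Gorenstein canonical Fano variety of dimension $n\geq3$ has degree at most $2t_{n-1}^2$. This value is attained by a weighted projective space of index $2t_{n-1}$. The bound is known for $3$-folds \cite{prokhorov}, for toric varieties \cite{bkn}, and for $\mathbb Q$-factorial $4$-folds of Picard number one \cite{by}. We prove it whenever the index is at least that of the conjectural maximizer.

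\begin{thm}\label{thm.degree}
Let $X$ be a Gorenstein canonical weak Fano variety of dimension $n\geq 2$ with $q_{\mathbb Q}(X)\geq 2t_{n-1}$. Then $(-K_X)^n\leq 2t_{n-1}^2$, and this is optimal.
\end{thm}

We do not prove Nill's conjecture for smaller indices (see Remark \ref{rem.limit}), and we do not classify the cases of equality in either theorem.

\section{Preliminaries}

The ground field is $\mathbb C$, and our terminology follows \cite{km}.

\subsection{Singularities and Fano indices}\label{sub.index}

A variety $X$ is \emph{Gorenstein canonical} if it has canonical singularities and $K_X$ is Cartier. If $X$ is also weak Fano, then $\Cl(X)$ is finitely generated, and
\[
q_{\mathbb Q}(X):=\max\{q\in\mathbb Z_{>0}\mid -K_X\sim_{\mathbb Q}qA\text{ for some }A\in\Cl(X)\}.
\]

Let $f\colon X\to X_0$ be the anticanonical model. Then $X_0$ is a Gorenstein canonical Fano variety of the same degree, and $-K_{X_0}\sim_{\mathbb Q}qf_*A$. By the relative base point free theorem \cite[Theorem 3.24]{km}, $f_*A$ is Cartier outside the image of the non-Cartier locus of $A$. So it suffices to prove our theorems for Fano varieties.

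\emph{From now on, $X$ is a Gorenstein canonical Fano variety of dimension $n\geq2$, and $L:=-K_X\sim_{\mathbb Q}qA$.}

\begin{lem}\label{lem.integer}
Suppose that $A$ is Cartier outside a closed subset of dimension less than $m$. Then $L^d\cdot Y\geq q^{d-m}$ for every subvariety $Y\subset X$ of dimension $d\geq m$.
\end{lem}

\begin{proof}
Write $L$ as a difference of very ample divisors. The intersection of $m$ general very ample divisors misses the non-Cartier locus of $A$. Hence the positive number $A^{d-m}\cdot L^m\cdot Y$ is an integer.
\end{proof}

\subsection{Products and sums}

Induction on $j$ gives
\begin{equation}\label{eq.sylvester}
\prod_{i<j}\frac1{t_i+1}=\frac1{t_j}=1-\sum_{i<j}\frac1{t_i+1}.
\end{equation}

\begin{lem}\label{lem.major}
Let $a_1\geq\dots\geq a_r>0$ and $b_1,\dots,b_r>0$. Put $S_j=\sum_{i\leq j}(b_i-a_i)$. If $S_j\geq0$ for $j<r$ and $S_r\leq0$, then $a_1\cdots a_r\geq b_1\cdots b_r$.
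\end{lem}

\begin{proof}
Summation by parts gives
\[
\sum_i\log\frac{b_i}{a_i}\leq\sum_i\frac{b_i-a_i}{a_i}
=\sum_{j<r}S_j\Big(\frac1{a_j}-\frac1{a_{j+1}}\Big)+\frac{S_r}{a_r}\leq0.\qedhere
\]
\end{proof}

\subsection{Slopes}

Let $\Gamma$ be the set of linear maps $\gamma\colon\Cl(X)_{\mathbb R}\to\mathbb R$ that are non-negative on effective divisors and satisfy $\gamma(L)=1$. It is non-empty, convex and closed. It is also bounded, since $aL\pm B$ are effective classes for any Weil divisor $B$ and $a\gg0$. We put $\deg_\gamma\mathcal G:=\gamma(c_1(\mathcal G))$ for a coherent sheaf $\mathcal G$. Subsets of codimension two play no role here.

On a small $\mathbb Q$-factorialization of $X$, each $\gamma\in\Gamma$ is a movable curve class. So by \cite[\S\,2 and Theorem 4.2]{gkp}, Harder--Narasimhan filtrations exist for $\gamma$, and reflexive tensor products and symmetric powers of $\gamma$-semistable sheaves are $\gamma$-semistable.

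For a torsion-free sheaf $\mathcal E$, let $\mu_1(\gamma)\geq\mu_2(\gamma)\geq\cdots$ be the slopes of the Harder--Narasimhan quotients, each repeated according to its rank. Put $p_j(\gamma):=\mu_1(\gamma)+\dots+\mu_j(\gamma)$.

\begin{lem}\label{lem.polygon}
The function $p_j$ is convex and lower semicontinuous on $\Gamma$. Suppose that $\mu_j(\gamma)>\mu_{j+1}(\gamma)$, and let $\mathcal R$ be the term of rank $j$ of the Harder--Narasimhan filtration. Let $\gamma'\in\Gamma$ and $\gamma_\varepsilon=(1-\varepsilon)\gamma+\varepsilon\gamma'$. Then $p_j(\gamma_\varepsilon)=\deg_{\gamma_\varepsilon}\mathcal R$ for $0<\varepsilon\ll1$.
\end{lem}

\begin{proof}
The polygon $j\mapsto p_j(\gamma)$ is the upper concave envelope of the points $(\rank\mathcal G,\deg_\gamma\mathcal G)$ for $\mathcal G\subset\mathcal E$. So $p_j$ is a supremum of linear functions of $\gamma$, which proves the first claim.

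Take $c$ with $\mu_j>c>\mu_{j+1}$ and put $\phi_\gamma(\mathcal G)=\deg_\gamma\mathcal G-c\rank\mathcal G$. If $\mathcal G\neq\mathcal R$ is saturated, then either $\rank(\mathcal G\cap\mathcal R)<j$ or $\mathcal G$ has non-zero image in $\mathcal E/\mathcal R$. Hence
\[
\phi_\gamma(\mathcal G)\leq\phi_\gamma(\mathcal R)-\min\{\mu_j-c,\ c-\mu_{j+1}\}.
\]
As $\phi_{\gamma'}$ is bounded above, $\mathcal R$ still maximizes $\phi_{\gamma_\varepsilon}$ for small $\varepsilon$. So it lies on the polygon of $\gamma_\varepsilon$.
\end{proof}

\subsection{Pull-backs of Weil divisors}

We shall restrict divisors that need not be $\mathbb Q$-Cartier. For a normal projective variety $Y$ with a marked smooth point $x$, let $W(Y)$ be the space of Weil $\mathbb R$-divisors whose support misses $x$.

\begin{defn}\label{def.pullback}
Let $\nu\colon Z\to Y$ be a finite morphism of such varieties that respects the marked points. A \emph{pull-back} along $\nu$ is a linear map $\rho\colon W(Y)\to W(Z)$ with the following property. If $P\subset Z$ is a prime divisor, $h\in\mathcal O_{Y,x}^*$, and $B\leq\Div h$ near the generic point of $\nu(P)$, then
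\[
\mult_P\rho(B)\leq\ord_P\nu^*h.
\]
\end{defn}

It follows from the definition that a pull-back preserves effectivity and agrees with $\nu^*$ on Cartier divisors, and that a composition of pull-backs is a pull-back. Every divisor class has a representative in $W(Y)$, so $\rho$ induces a map $\Cl(Y)_{\mathbb R}\to\Cl(Z)_{\mathbb R}$.

\begin{lem}\label{lem.pullback}
Pull-backs exist.
\end{lem}

\begin{proof}
Fix $P$, and let $\eta$ be the generic point of $\nu(P)$. Let $W_\eta$ be the $\mathbb Q$-vector space spanned by the prime divisors that contain $\eta$ and miss $x$. Let $W'_\eta$ be the subspace spanned by the germs at $\eta$ of $\Div h$ for $h\in\mathcal O_{Y,x}^*$. Since $Y$ is normal, $\Div h\mapsto\ord_P\nu^*h$ is a well-defined linear form on $W'_\eta$, and it is non-negative on effective elements.

Every element of $W_\eta$ is bounded above by an element of $W'_\eta$. Indeed, on an affine open set containing $\eta$ and $x$, some regular function vanishes on its support but not at $x$. By the M.~Riesz extension theorem, the form extends to a linear map $W_\eta\to\mathbb R$ that is non-negative on effective elements. Let $\mult_P\rho$ be the resulting form on $W(Y)$. It vanishes on $B$ unless $\nu(P)$ lies in the support of $B$, so $\rho(B)\in W(Z)$.
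\end{proof}

\subsection{Foliations and the canonical extension}\label{sub.fol}

A \emph{foliation} is a saturated subsheaf $\mathcal F$ of the tangent sheaf that is closed under the Lie bracket. It is \emph{algebraically integrable} if its leaf through a very general point is open in its Zariski closure. In this case $\mathcal F$ is induced by a fibration on some resolution. We use the effectivity of the boundary of a general log leaf, in the following form.

\begin{prop}[{\cite[\S\,3]{ad}; see also \cite[\S\,3.6]{druel}}]\label{prop.logleaf}
Let $\mathcal F$ be an algebraically integrable foliation on a normal $\mathbb Q$-factorial projective variety $Y$. Let $\nu\colon Z\to Y$ be the normalization of the closure of a general leaf. Let $\theta$ be a rational section of $\det\mathcal F$ whose divisor does not contain $\nu(Z)$, and let $\theta_Z$ be the induced rational section of $\det\mathcal T_Z$. Then $\Div\theta_Z\geq\nu^*\Div\theta$.
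\end{prop}

Let $X^\circ\subset X$ be a smooth open subset whose complement has codimension at least two. Consider the $\mathbb G_m$-bundle
\[
\pi\colon M=\operatorname{Spec}_{X^\circ}\bigoplus_{j\in\mathbb Z}\mathcal O(jA)\longrightarrow X^\circ.
\]
The $\mathbb G_m$-invariant vector fields on $M$ define a reflexive sheaf $\mathcal E$ on $X$, the \emph{canonical extension}. On $X^\circ$ we have $\pi^*\mathcal E=\mathcal T_M$ and an exact sequence
\[
0\to\mathcal O\to\mathcal E\to\mathcal T_X\to0.
\]
In the rest of the paper, $\mu_j$ and $p_j$ refer to $\mathcal E$. Since $c_1(\mathcal E)=L$, we have $p_{n+1}=1$.

\begin{defn}
Let $\gamma\in\Gamma$. A \emph{positive term} for $\gamma$ is a term $\mathcal R$ of the Harder--Narasimhan filtration of $\mathcal E$, of rank $1\leq r\leq n+1$, such that $\mu_r>0$. We put
\[
\Pi(\mathcal R):=\mu_1\cdots\mu_r.
\]
We call $\mathcal R$ \emph{radial} if it contains $\mathcal O$. Otherwise $\mathcal R\to\mathcal T_X$ is injective, because $\mathcal R$ is saturated.
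\end{defn}

Given $\gamma$, we shrink $X^\circ$ so that all terms are subbundles on it. For a positive term $\mathcal R\neq\mathcal E$, the map $\wedge^2\mathcal R\to\mathcal E/\mathcal R$ induced by the bracket vanishes, since $2\mu_r>\mu_{r+1}$. Thus every positive term gives a regular foliation $\pi^*\mathcal R$ on $M$. The saturation $\mathcal F$ of the image of $\mathcal R$ in $\mathcal T_X$ is then a foliation on $X$. It has rank $r-1$ if $\mathcal R$ is radial, and rank $r$ otherwise.

\section{Slopes of the canonical extension}\label{sec.slope}

Fix $\gamma\in\Gamma$ and a very general point $y\in M$, and put $x=\pi(y)$. Fix a positive integer $c$ such that $cqA\sim cL$ is very ample. Its sections are functions on $M$, and they define an unramified morphism $\varphi\colon M\to\mathbb A^{N+1}$ over the embedding $X\subset\mathbb P^N$.

For a positive term $\mathcal R$, let $\Lambda$ be the germ at $y$ of the leaf of $\pi^*\mathcal R$. Let $\widehat Z\subset\mathbb A^{N+1}$ be the Zariski closure of $\varphi(\Lambda)$, and let $\nu\colon Z\to X$ be the normalization of the Zariski closure of $\pi(\Lambda)$. We also write $L$ for $\nu^*L$. We first bound the degree of $Z$ by the slopes.

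\begin{prop}\label{prop.degree}
Let $\mathcal R$ be a positive term of rank $r$, and put $\Pi=\Pi(\mathcal R)$.
\begin{enumerate}
\item We have $\dim\widehat Z=r$ and $\deg\widehat Z\leq c^r/\Pi$. In particular, $\mathcal F$ is algebraically integrable.
\item If $\mathcal R$ is radial, then $\dim Z=r-1$ and $q\,L^{r-1}\cdot Z\leq1/\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard $H_j=H^0(X,\mathcal O_X(jA))$ as a space of functions on $M$. Let $N_k$ be the dimension of the restriction of $H_0\oplus\dots\oplus H_k$ to $\Lambda$, and put $N_{-1}=0$. The sheaf
\[
\mathcal W_k=\bigoplus_{j=0}^k H_j\otimes\mathcal O(-jA)
\]
pulls back to the trivial bundle on $M$ with fiber $H_0\oplus\dots\oplus H_k$. Taking jets of order less than $b$ along the leaves is $\mathbb G_m$-equivariant, so its kernel descends to a saturated subsheaf $\mathcal K^b\subset\mathcal W_k$. On $X^\circ$ we have
\[
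\mathcal K^b/\mathcal K^{b+1}\hookrightarrow\Sym^b\mathcal R^*.
\]
Put $\mathcal Q_k=\mathcal W_k/\mathcal K^b$ for $b\gg0$. It has rank $N_k$ because $y$ is very general.

We estimate the degree of $\mathcal Q_k$ from both sides. There are inclusions $\mathcal Q_{j-1}\subset\mathcal Q_j$, whose cokernels are quotients of the semistable sheaves $H_j\otimes\mathcal O(-jA)$ of slope $-j/q$. Hence
\[
\deg_\gamma\mathcal Q_k\geq-\sum_{j\leq k}\frac jq(N_j-N_{j-1})=-\frac kqN_k+\frac1q\sum_{j<k}N_j.
\]
On the other hand, $\Sym^b\mathcal R^*$ has a filtration with semistable quotients. Their slopes, repeated according to rank, are the numbers $-\beta\cdot\mu=-\sum_i\beta_i\mu_i$ for $\beta\in\mathbb Z_{\geq0}^r$ with $|\beta|=b$. So $\deg_\gamma\mathcal Q_k$ is at most the sum of $-\beta\cdot\mu$ over some $N_k$ distinct multi-indices. Therefore
\[
\frac1q\sum_{j<k}N_j\leq\sum_{\beta\in\mathbb Z_{\geq0}^r}\max\Big\{\frac kq-\beta\cdot\mu,\,0\Big\}
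=\Big(\frac1\Pi+o(1)\Big)\frac{(k/q)^{r+1}}{(r+1)!}.
\]
Consequently, for $v>0$ and an integer $d\geq r$,
\begin{equation}\label{eq.growth}
N_j\geq(v+o(1))\frac{(j/q)^d}{d!}\quad\Longrightarrow\quad d=r\ \text{ and }\ v\leq\frac1\Pi.
\end{equation}

Let $d=\dim\widehat Z\geq r$. The number $N_{cqa}$ is at least the dimension of the space of polynomials of degree at most $a$ restricted to $\widehat Z$, which is $(\deg\widehat Z+o(1))a^d/d!$. As $N_j$ is non-decreasing, \eqref{eq.growth} applies with $v=\deg\widehat Z/c^d$. This proves (1).

Suppose that $\mathcal R$ is radial. Then the Zariski closure of $\Lambda$ is $\mathbb G_m$-invariant. So $\dim Z=r-1$ and $N_j=\sum_{i\leq j}\dim H_i|_\Lambda$. For $i\gg0$, write $i=i_0+cqa$, where $i_0$ is bounded and $H_{i_0}$ has a section not vanishing at $x$. Multiplication by this section gives
\[
\dim H_i|_\Lambda\geq\dim H^0(X,caL)|_{\nu(Z)}=(L^{r-1}\cdot Z+o(1))\frac{(i/q)^{r-1}}{(r-1)!}.
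\]
After summing over $i$, we apply \eqref{eq.growth} with $v=q\,L^{r-1}\cdot Z$ to get (2).
\end{proof}

Suppose now that $\mathcal R$ is not radial. Then the projection $\widehat Z\dashrightarrow Z$ is generically finite, say of degree $e$. Let $\sigma$ be a linear form that is non-zero on $\widehat Z$, and let $H_\sigma\subset X$ be the corresponding hyperplane section. Using the norm from $\mathbb C(\widehat Z)$ to $\mathbb C(Z)$, define
\begin{equation}\label{eq.G}
G:=\frac1c\Big(\nu^*H_\sigma-\frac1e\Div\Nm(\sigma)\Big)\sim_{\mathbb Q}L.
\end{equation}
The ratio of two linear forms is a rational function on $Z$, so $G$ does not depend on $\sigma$.

\begin{lem}\label{lem.G}
If $\mathcal R$ is a non-radial positive term of rank $r$, then $L^r\cdot Z$ and all coefficients of $G$ are at most $1/\Pi(\mathcal R)$.
\end{lem}

\begin{proof}
Let $G^+$ be the positive part of $G$. Since $L$ is ample and Cartier, $L^{r-1}\cdot P\geq1$ for every prime divisor $P\subset Z$. So it suffices to prove that $L^{r-1}\cdot G^+\leq1/\Pi(\mathcal R)$.

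Take $r-1$ general linear forms. They cut out a smooth curve $C$ in the smooth locus of $Z$. Their zero locus on $\widehat Z$ contains, as a union of components, a curve $\widehat C$ of degree $e$ over $C$. By B\'ezout's theorem, $\deg\widehat C\leq\deg\widehat Z$. A general linear form $\sigma$ has $\deg\widehat C$ poles on the smooth projective model of $\widehat C$, and its norm has at most as many poles on $C$. By \eqref{eq.G}, the polar divisor of this norm is $ce\,G^+|_C$. Hence
\[
c^re\,L^{r-1}\cdot G^+\leq\deg\widehat Z\leq c^r/\Pi(\mathcal R).\qedhere
\]
\end{proof}

The variety $\nu(Z)$ is smooth at $x$, and we use $x$ as the marked point of both $X$ and $Z$. The next proposition goes in the opposite direction to Proposition \ref{prop.degree}.

\begin{prop}\label{prop.leaf}
Let $\mathcal R$ be a non-radial positive term, and let $\rho$ be any pull-back along $\nu\colon Z\to X$. Then there is an effective divisor $\Theta\in W(Z)$ such that
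\[
\rho\big(c_1(\mathcal E/\mathcal R)\big)\sim_{\mathbb R}\Pi(\mathcal R)\,L+\Theta.
\]
\end{prop}

\begin{proof}
Let $r=\rank\mathcal R$. Take a rational section $\theta$ of $\det\mathcal R$ that generates it at $x$, and put $R=\Div\theta$. Near $x$, the sheaf $\mathcal R$ is identified with the regular foliation $\mathcal F$. So $\theta$ induces a rational section $\theta_Z$ of $\det\mathcal T_Z$ that generates it at $x$. Put
\[
\Delta:=\Div\theta_Z-\rho(R)\in W(Z).
\]
Then $\rho(c_1(\mathcal E/\mathcal R))\sim_{\mathbb R}(K_Z+L)+\Delta$.

\emph{Step 1. The divisor $K_Z+L$ is linearly equivalent to an effective divisor $\Theta_0\in W(Z)$.}

Take a resolution $g\colon Y\to X$, independent of $x$, on which $\mathcal F$ is induced by a fibration. Since $X$ is Gorenstein canonical, $K_Y+g^*L$ is linearly equivalent to an effective exceptional divisor. Restrict this divisor to the fiber through $x$, which is a resolution of $Z$, and push it forward to $Z$.

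\emph{Step 2. The divisor $\Delta$ is effective.}

By \cite{bchm}, there is a small $\mathbb Q$-factorialization $X'\to X$ on which $-c_1(\mathcal R)$ is semiample over $X$. It is independent of $x$. Let $R'$ be the strict transform of $R$, and let $\nu'\colon Z'\to X'$ be the normalization of the strict transform of $\nu(Z)$. On $X'$, the divisor of $\theta$ as a section of $\det\mathcal F$ is $R'$ plus an effective divisor that misses $x$. So Proposition \ref{prop.logleaf} gives $\Div\theta_{Z'}\geq\nu'^*R'$.

Let $P\subset Z$ be a prime divisor with strict transform $P'\subset Z'$. Let $U\subset X$ be an affine open set containing $x$ and the generic point of $\nu(P)$. For sufficiently divisible $a>0$, a general $h\in H^0(U,\mathcal O_X(-aR))$ generates $\mathcal O_{X'}(-aR')$ at $x$ and at the generic point of $\nu'(P')$. As $aR\leq\Div h$ on $U$, Definition \ref{def.pullback} gives
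\[
\mult_P\rho(R)\leq\frac1a\ord_P\nu^*h=\mult_{P'}\nu'^*R'\leq\ord_P\theta_Z.
\]

\emph{Step 3. If $P$ is a component of $G$, then $\mult_P\Delta\geq1$.}

Take general linear forms $\sigma,\sigma_2,\dots,\sigma_r$ and put $z_i=\sigma_i/\sigma$. The form
\[
\omega=d\log\sigma\wedge dz_2\wedge\dots\wedge dz_r
\]
on $M$ is $\mathbb G_m$-invariant, so it is a regular section of $\wedge^r\mathcal E^*$ on $X^\circ\setminus H_\sigma$. Put $h=\langle\omega,\theta\rangle$. Then $R\leq\Div h$ on $X\setminus H_\sigma$, which contains the generic point of $\nu(P)$. Moreover, $h$ is invertible at $x$ because $\varphi$ is unramified. Let $\omega_Z$ be the rational $r$-form on $Z$ induced by $\omega|_{\mathcal R}$. Then
\[
\mult_P\rho(R)\leq\ord_P\nu^*h=\ord_P\omega_Z+\ord_P\theta_Z.
\]

It remains to show that $\ord_P\omega_Z=-1$. The restriction of $d\log\sigma$ to $\mathcal R$ induces a rational $1$-form on $Z$ whose pull-back to $\widehat Z$ is $d\log\sigma$. Taking traces, we see that this $1$-form is $\frac1e\,d\log\Nm(\sigma)$. By \eqref{eq.G}, it has a logarithmic pole along $P$ with residue $-c\mult_PG\neq0$. Since $\nu$ is finite, the functions $z_2,\dots,z_r$ are algebraically independent on $P$. Hence $\omega_Z$ has a simple pole along $P$.

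Steps 2 and 3 and Lemma \ref{lem.G} show that $G\in W(Z)$ and $\Delta\geq\Pi(\mathcal R)G$. We take $\Theta=\Theta_0+\Delta-\Pi(\mathcal R)G$.
\end{proof}

Proposition \ref{prop.leaf} compares divisors, and not only their degrees. So it survives restriction to smaller leaves.

\begin{cor}\label{cor.test}
Let $\mathcal R_1\subset\dots\subset\mathcal R_l$ be non-radial positive terms for $\gamma$. Then there is $\gamma'\in\Gamma$ such that $\deg_{\gamma'}\mathcal R_i\leq1-\Pi(\mathcal R_i)$ for all $i$.
\end{cor}

\begin{proof}
The leaves through $x$ are nested and smooth at $x$. So there are finite morphisms $Z_1\to\dots\to Z_l\to X$. Choose a pull-back along each of them by Lemma \ref{lem.pullback}, and let $\rho\colon W(X)\to W(Z_1)$ be the composition. With $r=\dim Z_1$, put
\[
\gamma'(B):=\frac{L^{r-1}\cdot\rho(B)}{L^r\cdot Z_1}.
\]
The group $\Cl(X)$ is countable and $x$ is very general, so every effective class has an effective representative that misses $x$. Hence $\gamma'\in\Gamma$.

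Apply Proposition \ref{prop.leaf} to the composed pull-back $W(X)\to W(Z_i)$, and pull the result back to $Z_1$. This gives $\deg_{\gamma'}(\mathcal E/\mathcal R_i)\geq\Pi(\mathcal R_i)$.
\end{proof}

We now let $\gamma$ vary.

\begin{thm}\label{thm.slope}
Let $0\leq m\leq n$. Let $\tau_1\geq\dots\geq\tau_{n+1}>0$ be numbers with sum $1$ such that $\tau_j=1/(t_{j-1}+1)$ for $j\leq m$. Then there is $\gamma\in\Gamma$ for which one of the following holds.
\begin{enumerate}
\item We have $\mu_1+\dots+\mu_j\leq\tau_1+\dots+\tau_j$ for all $j$.
\item There is a positive term $\mathcal R$ of rank $r\leq n$ with $\Pi(\mathcal R)>\tau_1\cdots\tau_r$, and either $r>m$ or $\mathcal R$ is radial.
\end{enumerate}
\end{thm}

\begin{proof}
Put $T_j=\tau_1+\dots+\tau_j$. By Lemma \ref{lem.polygon}, the function
\[
\Phi(\gamma)=\max_{1\leq j\leq n}\big(p_j(\gamma)-T_j\big)
\]
attains its minimum $\eta$ at some point $\gamma$ of the compact set $\Gamma$. If $\eta\leq0$, then (1) holds. So assume that $\eta>0$, and let $J$ be the set of $j\in\{1,\dots,n\}$ with $p_j(\gamma)=T_j+\eta$.

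Let $j\in J$. Comparing $p_j$ with $p_{j-1}$ and $p_{j+1}$, we get
\begin{equation}\label{eq.break}
\mu_j\geq\tau_j\geq\tau_{j+1}\geq\mu_{j+1}.
\end{equation}
The last inequality is strict if $j+1\notin J$; for $j=n$ this uses $p_{n+1}=T_{n+1}$. By Lemma \ref{lem.major},
\begin{equation}\label{eq.product}
\mu_1\cdots\mu_j\geq(\tau_1+\eta)\tau_2\cdots\tau_j>\tau_1\cdots\tau_j.
\end{equation}
In particular, there is a positive term of rank $\max J$. If $\max J>m$, then (2) holds.

So assume that $J\subset\{1,\dots,m\}$. The middle inequality in \eqref{eq.break} is strict for $j<m$. Hence there is a positive term $\mathcal R_j$ of rank $j$ for every $j\in J$. If one of them is radial, then (2) holds.

Otherwise, let $\gamma'$ be given by Corollary \ref{cor.test}. By \eqref{eq.product} and \eqref{eq.sylvester},
\[
\deg_{\gamma'}\mathcal R_j<1-\frac1{t_j}=T_j\qquad\text{for all }j\in J.
\]
Put $\gamma_\varepsilon=(1-\varepsilon)\gamma+\varepsilon\gamma'$ with $0<\varepsilon\ll1$. For $j\in J$, Lemma \ref{lem.polygon} gives $p_j(\gamma_\varepsilon)-T_j<(1-\varepsilon)\eta$. For $j\notin J$, the convexity of $p_j$ gives $p_j(\gamma_\varepsilon)-T_j<\eta$. Thus $\Phi(\gamma_\varepsilon)<\eta$, which contradicts the choice of $\gamma$.
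\end{proof}

\section{Fano indices and degrees of Gorenstein canonical Fano varieties}\label{sec.index}

We begin with the varieties whose slopes serve as the numbers $\tau_j$.

\begin{ex}\label{ex.wps}
Let $0\leq m\leq n-1$, and put $t=t_m$, $k=n-m$ and $Q=t(t+k)$. Consider the $n$-fold
\[
\mathbb P\Big(\frac Q{t_0+1},\dots,\frac Q{t_{m-1}+1},\ t,\ \underbrace{1,\dots,1}_{k}\Big).
\]
The weights divide $Q$, and their sum is $Q$ by \eqref{eq.sylvester}.

Suppose that $\gcd(k,t)=1$. A prime factor of $t+k$ divides exactly the first $m$ weights. A prime factor of $t$ divides exactly one of the pairwise coprime numbers $t_0+1,\dots,t_{m-1}+1$, so it also divides exactly $m$ weights. Hence this weighted projective space is well formed, and its singular locus has dimension $m-1$. It is Gorenstein and toric, so it is canonical. Its index is $Q$.

For instance, $\mathbb P(5,2,1,1,1)$ has isolated singularities and index $10$, and $\mathbb P(21,14,6,1)$ has index $42$.
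\end{ex}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $m=s+1$, and define $t$, $k$ and $Q$ as in Example \ref{ex.wps}, with no coprimality assumption. That example proves the last assertion. We have to show that $q\leq Q$.

Let $\tau_1,\dots,\tau_{n+1}$ be the weights in Example \ref{ex.wps} divided by $Q$. Then
\[
\tau_1\cdots\tau_r=\begin{cases}1/t_r&\text{if }r\leq m,\\ 1/Q^{r-m}&\text{if }r>m.\end{cases}
\]
Take $\gamma$ as in Theorem \ref{thm.slope}. In case (1) we have $\mu_{n+1}\geq\tau_{n+1}>0$. So $\mathcal E$ is a positive term, and $\Pi(\mathcal E)\geq\tau_1\cdots\tau_{n+1}$ by Lemma \ref{lem.major}. Thus in both cases there is a positive term $\mathcal R$ of some rank $r$ with $\Pi(\mathcal R)\geq\tau_1\cdots\tau_r$, such that $r>m$ or $\mathcal R$ is radial.

If $r\leq m$, then $\mathcal R$ is radial, and Proposition \ref{prop.degree}(2) gives $q\leq1/\Pi(\mathcal R)\leq t_r\leq Q$.

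Suppose that $r>m$. If $\mathcal R$ is radial, then $q^{r-m}\leq q\,L^{r-1}\cdot Z\leq1/\Pi(\mathcal R)$ by Lemma \ref{lem.integer} and Proposition \ref{prop.degree}(2). If not, then $q^{r-m}\leq L^r\cdot Z\leq1/\Pi(\mathcal R)$ by Lemmas \ref{lem.integer} and \ref{lem.G}. Either way $q^{r-m}\leq Q^{r-m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Apply Theorem \ref{thm.main} with $s=n-2$, and with $s=0,1,2$. For $s=n-2$, the bound is $t_{n-1}(t_{n-1}+1)=t_n$, and the coprimality condition holds.
\end{proof}

For the degree we need one more estimate, which handles radial terms of rank $n$ (compare the study of pencils in \cite{by}).

\begin{lem}\label{lem.pencil}
Let $Z$ be the closure of a general leaf of an algebraically integrable foliation of rank $n-1$ on $X$. If $v:=L^{n-1}\cdot Z<q$, then $L^n\leq2v^2$.
\end{lem}

\begin{proof}
A resolution of $X$ has irregularity zero, so the leaves form a linear pencil without fixed components. Take $a\gg0$ prime to $q$. Let $S$ be the intersection of $n-2$ general members of $|aL|$, which is a surface with du Val singularities. Let $C$ be a general member of the induced pencil on $S$.

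The number $A\cdot C=a^{n-2}v/q$ is not an integer. So $C$ meets the finite set of points of $S$ at which $X$ is singular, and the pencil on $S$ has a base point. Hence the base locus on $X$ has a component of codimension two. As $L$ is ample and Cartier, the pencil on $S$ has at least $a^{n-2}$ base points.

On the minimal resolution of $S$, write the pull-back of $C$ as $\widetilde C+\sum_p\Xi_p$, where $\widetilde C$ is the strict transform and $\Xi_p$ lies over the singular point $p$. Then $C^2=\widetilde C^2-\sum_p\Xi_p^2$. Since $\widetilde C$ moves, $\widetilde C^2$ is at least the number of smooth base points. Over a singular base point $p$, there is a $(-2)$-curve $E$ with $-\Xi_p\cdot E=\widetilde C\cdot E\geq1$. The Cauchy--Schwarz inequality then gives $-\Xi_p^2\geq1/2$. Thus $C^2\geq a^{n-2}/2$, and the Hodge index theorem yields
\[
(a^{n-2}v)^2=(L\cdot C)^2\geq(L|_S)^2\,C^2\geq\tfrac12a^{2n-4}L^n.\qedhere
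\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.degree}]
Put $t=t_{n-1}$ and $q=q_{\mathbb Q}(X)\geq2t$. By Lemma \ref{lem.pencil}, we are done as soon as we find a radial positive term of rank $n$ with $L^{n-1}\cdot Z\leq t$. Apply Theorem \ref{thm.slope} with $m=n$ and $\tau_{n+1}=1/t_n$.

In case (2), the term $\mathcal R$ is radial, and $q\leq q\,L^{r-1}\cdot Z<t_r$ by Proposition \ref{prop.degree}(2). So $r=n$ and $L^{n-1}\cdot Z<(t+1)/2\leq t$.

In case (1), we have $\mu_n+\mu_{n+1}\geq1/t$. We compare the slopes with
\begin{equation}\label{eq.weights}
\Big(\frac1{t_0+1},\dots,\frac1{t_{n-2}+1},\frac1{2t},\frac1{2t}\Big).
\end{equation}
If $\mu_{n+1}\geq1/(2t)$, then $\Pi(\mathcal E)\geq1/(4t^3)$ by Lemma \ref{lem.major}. Proposition \ref{prop.degree}(2) gives $qL^n\leq4t^3$, so $L^n\leq2t^2$.

If $\mu_{n+1}<1/(2t)$, then $\mu_n>1/(2t)$. So there is a positive term $\mathcal R$ of rank $n$, and $\Pi(\mathcal R)\geq1/(2t^2)$ by Lemma \ref{lem.major}. If $\mathcal R$ is not radial, then $Z=X$, and $L^n\leq2t^2$ by Lemma \ref{lem.G}. If it is radial, then $L^{n-1}\cdot Z\leq2t^2/q\leq t$.

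Finally, the weighted projective space whose weights are $2t$ times the numbers \eqref{eq.weights} is Gorenstein canonical, of index $2t$ and degree $2t^2$.
\end{proof}

\begin{rem}\label{rem.limit}
In Theorem \ref{thm.degree}, the main role of the assumption on the index is to exclude radial terms of small rank. For such a term, Proposition \ref{prop.degree}(2) bounds the index, which is enough for Theorem \ref{thm.main}. It does not bound the degree of $X$ in the directions transverse to the leaves. This is what prevents us from proving Nill's conjecture in full.
\end{rem}

\begin{rem}
Theorem \ref{thm.main} fails without the Gorenstein assumption, since $\mathbb P(5,6,22,33)$ is canonical of index $66>t_3$. In the proof, this assumption enters through the integrality of $L$-degrees, most importantly in Lemma \ref{lem.G}.
\end{rem}

\end{document}
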